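\documentclass[oneside,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\pint}{\int^{\prime}}
\newcommand{\Op}[1]{\Big[\,#1\,\Big]^{\wedge}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\phi}{\varphi}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
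\newtheorem*{notation}{Notation}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Breakdown of the time dependent Gross-Pitaevskii equation\\ and derivation of an atom-trimer system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For nonnegative pair interactions, a Bose-Einstein condensate in the Gross-Pitaevskii scaling remains a condensate and follows the Gross-Pitaevskii equation. We show that this can fail without the sign condition, even for product initial states and a nonnegative Hamiltonian. We construct a fixed bounded, spherically symmetric interaction of compact support and positive scattering length for which a positive fraction of the particles binds into triples within arbitrarily short macroscopic times. The cause is a three body bound state of energy zero.

We also derive the equations which replace the Gross-Pitaevskii equation. They describe an atomic condensate coherently coupled to a condensate of trimers. They hold for all times, for every initial condensate of bounded energy per particle.
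\end{abstract}

\section{Introduction}

Consider $N$ bosons in $\R^3$ in the Gross-Pitaevskii scaling,
\begin{equation}\label{schroe}
i\partial_t\Psi_N^t=H_N\Psi_N^t,\qquad H_N=-\sum_{j=1}^N\Delta_j+\sum_{j<k}N^2v\big(N(x_j-x_k)\big).
\end{equation}

\begin{assumption}\label{Av}
The function $v$ is real, bounded, spherically symmetric and independent of $N$. It vanishes for $|x|>R_0$, where $R_0\geq1$.
\end{assumption}

Let $a$ be the scattering length of $v$, and let $\mu^\Psi$ be the reduced one particle density matrix of $\Psi$, with trace one. For $v\geq0$ and suitable initial states, $\mu^{\Psi_N^t}$ converges to $|\phi^t\ra\la\phi^t|$, where
\begin{equation}\label{GP}
i\partial_t\phi=-\Delta\phi+8\pi a|\phi|^2\phi .
\end{equation}
This is due to Erd\H os, Schlein and Yau \cite{ESY1,ESY2}. Rates of convergence were obtained in \cite{P2,BOS,BS} and a norm approximation in \cite{COS}. Repulsive three body forces, which lead to a quintic equation, are treated in \cite{TV}.

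Pickl \cite{P1} removed the sign condition for the softer interactions $N^{3\beta-1}v(N^\beta x)$ with small $\beta$. He suggested that outside such regimes the particles may cluster and invalidate the effective equation. In the scaling \eqref{schroe}, Jeblick and Pickl \cite{JP} derived \eqref{GP} for interactions with a repulsive core and a small attractive part, using an operator inequality of Yin \cite{Y}. Their Hamiltonians are nonnegative for every particle number, a property which also implies $a\geq0$ \cite{S}. It is natural to ask whether this property can take the place of $v\geq0$.

We prove that it cannot. We construct a $v$ with $a>0$ and $H_N\geq0$ for all $N$ such that clustering occurs even from a product state. The clusters are bound states of three particles with energy zero, which we call trimers. For this $v$, and for every $v$ satisfying the two assumptions of Section \ref{seccount}, the limit of \eqref{schroe} is
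\begin{equation}\label{sys}
\begin{aligned}
i\partial_t\phi&=-\Delta\phi+\big(8\pi a|\phi|^2+\lambda_{13}|\chi|^2\big)\phi+3\kappa\,\overline\phi^{\,2}\chi,\\
i\partial_t\chi&=-\tfrac13\Delta\chi+\big(\lambda_{13}|\phi|^2+\lambda_{33}|\chi|^2\big)\chi+\kappa\,\phi^3 .
\end{aligned}
\end{equation}
Here $\phi$ describes the unbound particles, or atoms, and $\chi$ describes the trimers. The real constants $\kappa$, $\lambda_{13}$ and $\lambda_{33}$ come from the zero energy problems of three, four and six particles, and $\kappa$ is never zero. Trimer condensates coupled to atomic ones have been discussed in physics, see Braaten, Hammer and Kusunoki \cite{BHK}. We know of no earlier derivation of such a system from \eqref{schroe}.

Two facts about three particles lie behind the construction. Baumgartner \cite{B} showed that they can bind although $a>0$. Gridnev \cite{G} showed that at the threshold of binding they have a square integrable ground state if no pair is bound or resonant. Our task is to control order $N$ such states at once. Each has kinetic energy of order $N^2$, so the usual a priori bound on $\|\nabla_1\Psi_N^t\|$ is false. Moreover, their wave function decays only like a power.

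In Section \ref{seccount} we subtract the trimers from the wave function and count close encounters. In Section \ref{secder} we show that the atom and trimer fields become commuting variables on states of bounded energy per particle, and we identify their equations of motion. The interaction is constructed in Section \ref{secex}. The counting uses Dyson's nearest neighbour argument \cite{D,LY}. The energy cutoff on the initial state is taken from \cite{ESY1}. The final passage through a Liouville equation follows the strategy of Ammari and Nier \cite{AN}.

\section{Counting atoms and trimers}\label{seccount}

Dilation by $N$ turns $H_N$ into $N^2H$, where
\[
H=-\sum_j\Delta_j+\sum_{j<k}v(x_j-x_k).
\]
All proofs use these units. The macroscopic length is now $N$, and bounded energy per particle means that $\la\Psi,H\Psi\ra$ is of order $1/N$.

\begin{notation}
We regard symmetric functions as functions of finite sets $Z\subset\R^3$ and put
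\[
\int F(Z)\,dZ=\sum_{n\geq0}\frac1{n!}\int F(\{x_1,\dots,x_n\})\,dx_1\cdots dx_n .
\]
Then $\F=L^2(dZ)$ is the bosonic Fock space, and $H$ acts in each sector of it. We use without comment the identity
\[
\int\sum_{A\subset Z}F(A,Z\setminus A)\,dZ=\iint F(A,Y)\,dA\,dY .
\]
Braces around single points are omitted. A set $A$ has centre of mass $X_A$ and size $\rho_A=(\sum_{x\in A}|x-X_A|^2)^{1/2}$. The symbol $\pint dA$ restricts $X_A$ to $[0,1]^3$. For translation invariant integrands it is the integral per unit volume. We write
\[
d(x,Y)=\dist(x,Y),\qquad m_s(x,Y)=\#\{y\in Y:|x-y|\leq s\},\qquad v(A,B)=\sum_{x\in A,\,y\in B}v(x-y).
\]
Fix a smooth nonincreasing $\theta$ with $\theta=1$ on $[0,1]$ and $\theta=0$ on $[2,\infty]$. Fix also a smooth radial probability density $j$ supported in $1\leq|x|\leq2$, and put $j_s=s^{-3}j(\cdot/s)$. Constants implied by $\lesssim$ never depend on $N$.
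\end{notation}

A triple is written $\tau=X+\xi$, with $X=X_\tau$, $\xi\in\R^6$ and $|\xi|=\rho=\rho_\tau$. We normalize $d\xi$ by $d\tau=dX\,d\xi$. On three particles $H=-\frac13\Delta_X+\h$, where $\h=-\Delta_\xi+W$ and $W$ is the sum of the three pair interactions.

\begin{assumption}\label{Aeta}
There is a symmetric function $\eta(\xi)$ with $\h\eta=0$, $\int\eta^2d\xi=1$ and $0<\eta\leq C(1+\rho)^{-4}$.
\end{assumption}

Put $\eta_0=\eta\one_{\rho\leq1}/\int_{\rho\leq1}\eta^2d\xi$. We view $\eta$ and $\eta_0$ as translation invariant functions of triples, and set $\eta(A)=\eta_0(A)=1$ if $A$ is a single point.

\begin{definition}\label{defamp}
With $d=d(X,Y)$ and $\tau=X+\xi$, define the trimer amplitude $\gamma_3=\gamma_3^\Psi$ and the atom amplitude $\gamma_1=\gamma_1^\Psi$ of a function $\Psi$ by
\begin{align*}
\gamma_3(X,Y)&=\big(1-\theta(d/100)\big)\int\eta_0(\xi)\,\Psi\big((X+\xi)\cup Y\big)\,d\xi,\\
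\sigma(\tau,Y)&=\theta(20\rho/d)\,\eta(\xi)\,\gamma_3(X,Y),\\
\gamma_1(x,Y)&=\Psi(x\cup Y)-\sum_{\{y,z\}\subset Y}\sigma\big(\{x,y,z\},Y\setminus\{y,z\}\big).
\end{align*}
Further, let
\[
\D(\Psi)=\iint\Big(|\nabla_x\gamma_1|^2+m_1(x,Y)|\gamma_1|^2+|\nabla_x\gamma_3|^2\Big)dx\,dY .
\]
A triple $\tau\subset Z$ is called isolated if $d=d(X_\tau,Z\setminus\tau)$ satisfies $d>100$ and $d>10\rho_\tau$.
\end{definition}

The function $\sigma(\tau,Z\setminus\tau)$ vanishes unless $\tau$ is isolated. An isolated triple consists of any one of its points and the two nearest neighbours of that point. Hence isolated triples are disjoint, and for every $x\in Z$
\begin{equation}\label{dec}
\Psi(Z)=\gamma_1(x,Z\setminus x)+\sigma(\tau,Z\setminus\tau).
\end{equation}
The last term is present only if $x$ belongs to an isolated triple $\tau$. In that case we also have
\begin{equation}\label{geo}
m_s(x,Z\setminus\tau)\leq m_{2s}(X_\tau,Z\setminus\tau)\qquad\text{for all }s>0 .
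\end{equation}

\begin{assumption}\label{Acoer}
There is a $C$ such that $\D(\Psi)\leq C\la\Psi,H\Psi\ra$ for every $n$ and every symmetric $\Psi\in H^1(\R^{3n})$.
\end{assumption}

This replaces positivity of $v$. It asks the energy to control the motion and the collisions of the atoms, and the centre of mass motion of the trimers. It implies $H\geq0$. Assumptions \ref{Av}, \ref{Aeta} and \ref{Acoer} are in force until the end of Section \ref{secder}. The first lemma does not use the last of them.

\begin{lemma}\label{lemeta}
Let $\kappa=\int W\eta\,d\xi$ and $K_\eta=\sup_{\rho\geq2}\rho^4\eta$. For $L\geq4$ let $\theta_L=\theta(\rho/L)$ and $k_L=\h(\theta_L\eta)$.
\begin{enumerate}
\item We have $\int_{L\leq\rho\leq2L}|\nabla\eta|^2\leq CK_\eta^2L^{-4}$ and $\|k_L\|_2\leq CK_\eta L^{-3}$. Here $C$ depends only on bounds for the negative part of $v$ and for its support.
\item If $|\omega-1|\lesssim\sum_{i<k}(1+|x_i-x_k|)^{-1}$, then $\int k_L\omega\,d\xi\to\kappa$ as $L\to\infty$. Moreover $\kappa<0$.
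\item Along any sequence $L\to\infty$, the functions $L^6k_L(L\,\cdot)$ are relatively compact in $L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The part of the support of $W$ in $\{\rho\leq4L\}$ has volume $O(L^3)$. In particular the integral defining $\kappa$ converges absolutely. Caccioppoli's inequality gives
\[
\int_{L\leq\rho\leq2L}|\nabla\eta|^2\lesssim\int_{L/2\leq\rho\leq4L}(L^{-2}+W_-)\eta^2 .
\]
Since $k_L=-2\nabla\theta_L\cdot\nabla\eta-\eta\Delta\theta_L$, (a) follows.

For (b), note that $\int k_L=\int W\theta_L\eta\to\kappa$ and $\|(\omega-1)\one_{\rho\leq2L}\|_2\lesssim L^2$. This gives the limit. Now choose $\omega=(1-R_0\sum_{i<k}|x_i-x_k|^{-1})_+$. Then $W\omega=0$, and $\Delta\omega$ is a nonzero positive measure. Therefore $\kappa=-\lim_L\int\theta_L\eta\,d(\Delta\omega)<0$.

For (c), the functions $\eta_L=L^4\eta(L\,\cdot)$ are bounded in $L^\infty\cap H^1$ locally in $\R^6\setminus\{0\}$, and $\Delta\eta_L\to0$ in $L^1_{\rm loc}$ there. A weak limit point $\eta_\infty$ is thus harmonic. Testing the equation for $\eta_L-\eta_\infty$ with a cutoff times $\eta_L-\eta_\infty$ shows that the convergence is strong in $H^1_{\rm loc}$. The formula for $k_L$ gives (c).
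\end{proof}

For $1\leq R\leq s$ we call $x\in Z$ \emph{$(R,s)$-exceptional} if $m_s(x,Z\setminus x)\geq3$, or if some point of $Z$ has distance in $[R,s]$ from $x$.

\begin{lemma}\label{lemcount}
Let $\Psi\in\F$ have at most $2N$ particles, and let $\la\Psi,(1+NH)\Psi\ra\leq1$. Then, for $p\in\{1,3\}$ and $1\leq R\leq s$:
\begin{enumerate}
\item $\iint|\gamma_p|^2\lesssim N$, $\ \iint|\nabla_x\gamma_p|^2\lesssim N^{-1}$ and $\int\sum_{x\in Z}|\nabla_x\Psi|^2\lesssim N$. The first bound needs only $\|\Psi\|\leq1$.
\item $\iint m_s|\gamma_p|^2\lesssim s^3/N$.
\item $\iint m_s^2|\gamma_3|^2\lesssim s^3$ and $\int|\Psi|^2\sum_{x\in Z}(m_s^2\one_{m_s\geq3})(x,Z\setminus x)\lesssim s^3$.
\item $\int\sum_{x}(|\Psi|^2+|\nabla_x\Psi|^2)\lesssim N/R^2+s^3/N$, where the sum runs over the $(R,s)$-exceptional points of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have
\begin{equation}\label{g3}
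|\gamma_3(X,Y)|^2\lesssim\one_{d>100}\int_{\rho\leq1}|\Psi((X+\xi)\cup Y)|^2d\xi .
\end{equation}
The triples on the right are isolated, hence disjoint. This bounds $\gamma_3$, and then $\sigma$ and $\gamma_1$. The second bound is Assumption \ref{Acoer}. The third follows from \eqref{dec} and
\begin{equation}\label{gradsig}
|\nabla_\tau\sigma|^2\lesssim\eta^2|\nabla\gamma_3|^2+(\eta^2+|\nabla\eta|^2)|\gamma_3|^2 .
\end{equation}

(b) Let $\Omega\subset\R^3$ be convex, let $S\subset\Omega$ be finite, and let $t\geq1$. Then
\begin{equation}\label{dyson}
\int_\Omega\one_{d(x,S)\leq t}|F|^2\lesssim t^3\int_\Omega\big(|\nabla F|^2+\one_{d(x,S)\leq1}|F|^2\big).
\end{equation}
Indeed, the part of $\Omega$ closest to $y\in S$ is star shaped about $y$, and on each ray $|F(u)|^2\lesssim\int_{1/2}^1|F|^2+\int_{1/2}^u|F'(w)|^2w^2dw$ for $u\geq1$. Recall that $\gamma_3=0$ for $d\leq1$. With $\Omega=\R^3$ and $S=Y$ we obtain (b) on the set where $m_s\leq162$.

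For larger $m_s$, tile $\R^3$ by cubes $Q$ of side $s$ and put $n_Q=|Z\cap Q|$. We claim that
\begin{equation}\label{cubes}
\int|\Psi|^2\sum_Qn_Q^2\one_{n_Q\geq6}\lesssim s^3\D(\Psi).
\end{equation}

Suppose first that $6\leq n_Q\leq162s^3$. Divide $Q$ into $\lfloor(n_Q/6)^{1/3}\rfloor^3$ equal cubes. At least half of its points lie in subcubes containing four points or more. Apply \eqref{dec} at each such point $x$. In either term the argument of $\gamma_p(\cdot,Y)$ lies in $3Q$, at distance at most $Csn^{-1/3}$ from $Y\cap Q$. Here $n=|Y\cap Q|$ is comparable with $n_Q$ and depends only on $Y$. Use \eqref{dyson} with $\Omega=3Q$, $S=Y\cap Q$ and $t=\max(1,Csn^{-1/3})$. Since $nt^3\lesssim s^3$, summation over $Q$ gives the required bound.

If $n_Q>162s^3$, divide $Q$ into $\lceil2s\rceil^3$ equal cubes. Again at least half of the points lie in subcubes containing four points or more. Such points $x$ belong to no isolated triple, so $\Psi(Z)=\gamma_1(x,Z\setminus x)$. By Cauchy-Schwarz, $n_Q^2\lesssim s^3\sum_xm_1(x,Z\setminus x)$, summed over these points. This proves \eqref{cubes}.

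A ball of radius $s$ meets at most $27$ cubes. Thus \eqref{cubes} gives $\int|\Psi|^2\sum_xm_s\one_{m_s>162}\lesssim s^3/N$. Using this with $2s$ in \eqref{g3} completes (b) for $\gamma_3$. Then \eqref{dec} and \eqref{geo} complete it for $\gamma_1$.

(c) follows from (b), \eqref{dec}, \eqref{geo} and $m_s\leq2N$.

(d) Apply \eqref{dec} at an exceptional point. In the term $\gamma_1$ we have $m_s\geq1$. In the term $\sigma$ we have $\rho\geq R/2$ or $m_{2s}(X_\tau,Z\setminus\tau)\geq1$. Now use (a), (b), \eqref{gradsig} and $\int_{\rho\geq R/2}(\eta^2+|\nabla\eta|^2)\lesssim R^{-2}$.
\end{proof}

We next describe the collision of two clusters at energy zero. Let $(p,q)$ be $(1,1)$, $(3,1)$ or $(3,3)$, and let $n=p+q$. For a translation invariant function $g$ of $n$ particles, define $\D'(g)$ like $\D(g)$, with $\pint dY$ in place of $\int dY$. Let $\mathcal Z_n$ be the space of symmetric, translation invariant $g\in L^2_{\rm loc}$ with $Hg=0$ and $\D'(g)<\infty$.

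\begin{lemma}\label{lemscat}
For $g\in\mathcal Z_n$ the limit
\[
c(g)=\lim_{R\to\infty}c_R(g),\qquad c_R(g)=\pint_{|B|=q}dB\int j_R(x-X_B)\,\eta_0(B)\,\gamma_p^g(x,B)\,dx,
\]
exists. If $c(g)=0$, then $g=0$.
\end{lemma}

\begin{proof}
For $l=1,3$ and almost every $Y$, the gradient of $\gamma_l^g(\cdot,Y)$ is in $L^2(\R^3)$. Hence there is a number $G_l(Y)$ for which Hardy's inequality
\begin{equation}\label{hardy}
\int\frac{|\gamma_l^g(x,Y)-G_l(Y)|^2}{|x-x_0|^2}\,dx\leq4\int|\nabla\gamma_l^g(x,Y)|^2dx
\end{equation}
holds with any centre $x_0$. The averages of $\gamma^g_l$ against $j_R$ converge to $G_l$ in $L^2_{\rm loc}(dY)$. So $c(g)$ exists. For $n=2$ we have $G_1=c(g)$, and for $n=4$ we have $G_3=c(g)$.

In the remaining cases $G=G_l$ is a translation invariant function of three or five particles. It is the local limit of
\[
G^R(Y)=\int_{|A|=l}j_R(X_A)\,\eta_0(A)\,g(A\cup Y)\,dA .
\]
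If $Y$ stays in a bounded set and $R$ is large, no isolated triple meets both $A$ and $Y$, and $A$ does not affect the cutoffs for triples in $Y$. Thus $\gamma_1^{G^R}$ is the corresponding average of $\gamma_1^g$. By Cauchy-Schwarz, the integral of $|\nabla\gamma_1^{G^R}|^2+m_1|\gamma_1^{G^R}|^2$ over a bounded set is $O(R^{-3}\D'(g))$. It follows that $\gamma_1^G=0$. Among five particles some particle belongs to no isolated triple, so in that case $G=0$ by \eqref{dec}. For three particles \eqref{dec} gives $G=\eta\int\eta_0G\,d\xi=c(g)\eta$.

Now let $c(g)=0$. Then $G_1=G_3=0$, and \eqref{dec} and \eqref{hardy} give $\pint|g|^2\rho_Z^{-2}dZ<\infty$. Since $Hg=0$, the function $g_L=\theta(\rho_Z/L)g$ has energy per unit volume $\pint|\nabla\theta(\rho_Z/L)|^2|g|^2$. This tends to zero. Apply Assumption \ref{Acoer} to $g_L$ times increasingly spread out functions of $X_Z$. It gives $\D'(g_L)\to0$, hence $\D'(g)=0$. By \eqref{hardy} both amplitudes vanish, and so does $g$.
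\end{proof}

Let $\omega_n$ be the element of $\mathcal Z_n$ with $c(\omega_n)=1$. It is real, by uniqueness. If $\mathcal Z_n=\{0\}$ we put $\omega_n=0$; the end of Section \ref{secder} shows that this does not happen. In either case
\begin{equation}\label{liou}
g=c(g)\,\omega_n\qquad\text{for all }g\in\mathcal Z_n .
\end{equation}
For two particles, Assumption \ref{Acoer} makes $-2\Delta+v$ coercive on the even functions in $\dot H^1(\R^3)$. By Lax-Milgram, $\omega_2$ is the usual scattering solution. It equals $1-a/|x|$ for $|x|>R_0$, and $\int v\,\omega_2\,dx=8\pi a$.

\section{Derivation of the atom-trimer system}\label{secder}

\begin{definition}\label{defconst}
The constant $\kappa$ in \eqref{sys} is that of Lemma \ref{lemeta}. For $p,q\in\{1,3\}$ we set
\[
\lambda_{pq}=\pint_{|B|=q}dB\int_{|A|=p}\eta(A)\,\eta(B)\,v(A,B)\,\omega_{p+q}(A\cup B)\,dA .
\]
\end{definition}

These integrals converge absolutely by Lemma \ref{lemtail} below. We have $\lambda_{11}=8\pi a$ and $\lambda_{13}=\lambda_{31}$. The two main results are stated in the units of \eqref{schroe}.

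\begin{theorem}\label{main}
Let $v$ satisfy Assumptions \ref{Av}, \ref{Aeta} and \ref{Acoer}. Let $\phi^0\in H^1(\R^3)$ with $\|\phi^0\|_2=1$, and let $\Psi_N^0$ be symmetric and normalized, with
\[
\la\Psi_N^0,H_N\Psi_N^0\ra\leq CN,\qquad\big\|\mu^{\Psi_N^0}-|\phi^0\ra\la\phi^0|\big\|_{op}\to0 .
\]
Then \eqref{sys} has a unique solution $(\phi^t,\chi^t)\in C(\R;H^1\times H^1)$ with initial value $(\phi^0,0)$, and the following statements hold.
\begin{enumerate}
\item For every $t$ we have $\big\|\mu^{\Psi_N^t}-|\phi^t\ra\la\phi^t|\big\|_{op}\to0$.
\item Let $N^{-1}\ll\ell_N\ll N^{-1/3}$. Let $\nu^t_{N,k}$ be $1/N$ times the expected spatial distribution, in $\Psi_N^t$, of those particles which have exactly $k$ others within distance $\ell_N$. For every $t$,
\[
\nu^t_{N,0}\to|\phi^t|^2dx,\qquad\nu^t_{N,2}\to3|\chi^t|^2dx,
\]
when tested with bounded continuous functions.
\item We have $1-\|\phi^t\|_2^2=3\|\chi^t\|_2^2$, and this equals $3\kappa^2\|\phi^0\|_6^6\,t^2+o(t^2)$ as $t\to0$, with $\kappa\neq0$.
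\end{enumerate}
\end{theorem}

\begin{theorem}\label{example}
There are interactions $v$ with $a>0$ which satisfy Assumptions \ref{Av}, \ref{Aeta} and \ref{Acoer}.
\end{theorem}

\begin{remark}
For these interactions and all small $t\neq0$, the largest eigenvalue of $\mu^{\Psi_N^t}$ has a limit strictly below one. So \eqref{GP} fails, whatever coupling constant is used. This applies to $(\phi^0)^{\otimes N}$, and equally to initial states with pair correlations and the Gross-Pitaevskii energy. No assumption on the purity of the condensate prevents it.

The effect is a resonance, and one real parameter of $v$ is tuned in the construction. Our proof uses compactness and gives no rate of convergence.
\end{remark}

\subsection{The field operators and their time derivatives}

Test functions $h$ are real and belong to $C_c^\infty(\R^3)$. Constants may depend on them. Let $0<\delta\leq1$ be fixed. For symmetric $\zeta$ with $|\zeta|\leq\eta\one_{\rho\leq2\delta N}$, define
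\begin{align*}
(b_1(h)\Psi)(Y)&=N^{-2}\int h(x/N)\,\Psi(x\cup Y)\,dx,\\
(b[\zeta](h)\Psi)(Y)&=N^{-2}\int h(X_\tau/N)\,\zeta(\xi)\,\Psi(\tau\cup Y)\,d\tau .
\end{align*}
Put $b_3^\delta(h)=b[\theta_{\delta N}\eta](h)$ and $b_1^\delta(h)=b_1(h)$. On $n$ particles $\|b_1(h)\|_{op}\leq(n/N)^{1/2}\|h\|_2$, and $b_1(h)$ is defined for all $h\in L^2$.

\begin{lemma}\label{lemccr}
On states with at most $2N$ particles, $\|b[\zeta](h)\|_{op}\lesssim\|\zeta\|_2+\delta^{1/2}$. Any two of the operators above satisfy $[b,b']=0$ and $\|[b,b'^*]\|_{op}\lesssim N^{-1}$.
\end{lemma}

\begin{proof}
Annihilation operators commute. The kernel $K=N^{-2}h(X/N)\zeta(\xi)$ satisfies $\|K\|_2^2\lesssim N^{-1}\|\zeta\|_2^2$. Regard $K(x,y,z)$ as an operator from $L^2(dx)$ to $L^2(dy\,dz)$. We have $\int\eta\,dx\lesssim(1+|y-z|)^{-1}$. Young's inequality at fixed $w=y-z$ therefore gives
\[
\|K\|_{op}^2\lesssim N^{-4}\int_{|w|\leq4\delta N}(1+|w|)^{-2}dw\lesssim\delta N^{-3}.
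\]
By Wick's rule, $[b,b'^*]$ for two such kernels is the sum of a number of size $O(\|K\|_2\|K'\|_2)$ and the second quantizations of a one body and a two body operator. Both of these have norm $O(\|K\|_{op}\|K'\|_{op})$. Hence
\[
\|[b,b'^*]\|_{op}\lesssim N^{-1}\big(\|\zeta\|_2\|\zeta'\|_2+\delta\big).
\]
The commutator $[b_1,b[\zeta]^*]$ creates a pair with a kernel of $L^2$ norm $O(N^{-2})$, and $[b_1,b_1'^*]$ is a number of size $O(N^{-1})$. Finally, the norms on successive sectors satisfy $\|b\|_{n+3}^2=\|bb^*\|_n\leq\|b\|_n^2+\|[b,b^*]\|_n$. Summation over $n$ gives the first claim.
\end{proof}

A direct computation gives
\begin{equation}\label{comm}
N^2[b_p^\delta(h),H]=b_p^\delta(-\Delta h/p)+\one_{p=3}\,S^\delta+T_p ,
\end{equation}
where, with $\theta_{\delta N}(A)=1$ for single points,
\begin{align*}
(S^\delta\Psi)(Y)&=\int h(X_\tau/N)\,k_{\delta N}(\xi)\,\Psi(\tau\cup Y)\,d\tau,\\
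(T_p\Psi)(Y)&=\int_{|A|=p}h(X_A/N)\,(\theta_{\delta N}\eta)(A)\,v(A,Y)\,\Psi(A\cup Y)\,dA .
\end{align*}
Lemma \ref{lemeta}(a) gives $\|S^\delta\|_{op}\lesssim\delta^{-3}$ on states with at most $2N$ particles. This term will convert atoms into trimers. The term $T_p$ describes collisions. The next lemma shows that only collisions of bounded extent, far from all other particles, matter. From now on
\[
r=N^{4/9}.
\]
We shall use that $N^{2/5}\ll r\ll N^{1/2}$.

\begin{lemma}\label{lemtail}
Let $\Phi$ and $\Psi$ be as in Lemma \ref{lemcount}, let $p\in\{1,3\}$, $\delta N\geq1$ and $2\leq R\leq r$. Then
\[
\iint_{|A|=p,\ \rho_A\leq2\delta N}\ \sum_{x\in A,\,y\in Y}\eta(A)\,|v(x-y)|\,|\Phi(Y)|\,|\Psi(A\cup Y)|\,dA\,dY\lesssim1 .
\]
The part in which $\diam A>R$, or $y$ is $(R/2,3r)$-exceptional in $Y$, is $\lesssim R^{-1}+\delta^{1/2}+r^{3/2}/N$. The integrals in Definition \ref{defconst} converge absolutely.
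\end{lemma}

\begin{proof}
Write $A=x\cup A'$ and $Z=A\cup Y$. For $s\in\{1,2,4,\dots\}$, the notation $u\sim s$ means $s/2<u\leq s$, or $u\leq1$ if $s=1$. Restrict to $\diam A\sim L$, so that $L\lesssim\delta N$ and $\int\eta(A)^2dA'\lesssim L^{-2}$. Put $\mathsf m=3+m_{L+R_0}(y,Y\setminus y)$. This number is determined by $(x,y,Z)$, and given these there are at most $\mathsf m^2$ choices of $A'$.

Expand $\Psi(Z)$ by \eqref{dec} at the point $y$. We distinguish four contributions $I_1,\dots,I_4$ and estimate each by Cauchy-Schwarz and Lemma \ref{lemcount}.

\emph{1. The term $\gamma_1^\Psi$, and the term $\sigma^\Psi$ when $x\notin\tau$.} The square of either term, summed over $x,y\in Z$ with $|x-y|\leq R_0$, has integral $O(1/N)$ by Lemma \ref{lemcount}(b) and \eqref{geo}. Put the weight $\mathsf m^{-1}$ on this factor and $\mathsf m$ on $\eta(A)\Phi$. Then
\[
I_1^2\lesssim\frac1N\,L^{-2}\int|\Phi|^2\sum_{y}\mathsf m^2\lesssim L^{-2}\Big(1+\frac{L^3}N\Big).
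\]

In the other cases $\tau=\{x,y,w\}$. Restrict to $|y-w|\sim s$. Then $\eta(\tau)\lesssim s^{-4}$, and the shapes of $\tau$ fill a volume $O(s^3)$.

\emph{2. The case $A=\{x,w,x'\}$.} Integrate $|\Phi|^2$ over $x,w,x'$ freely. In $\gamma_3^\Psi$, the particle $x'$ lies within $CL$ of $X_\tau$. Thus
\[
I_2^2\lesssim(sL)^{-8}\cdot s^3L^3N\cdot s^3\frac{L^3}N=(sL)^{-2}.
\]

If instead $w\in Y$, then $w$ is the nearest neighbour of $y$ in $Y$. In this case we also expand $\Phi(Y)$ by \eqref{dec} at $y$.

\emph{3. The term $\gamma_1^\Phi$.} Group $\eta(A)$ with $\gamma_1^\Phi$, and use \eqref{geo} to count the choices of $A'$ in the other factor. This gives
\[
I_3^2\lesssim L^{-2}\iint m_s|\gamma_1^\Phi|^2\cdot s^{-5}\iint(1+m_{2L})^2|\gamma_3^\Psi|^2\lesssim(sL)^{-2}\Big(1+\frac{L^3}N\Big).
\]

\emph{4. The term $\sigma^\Phi$.} Its triple is $\tau'=\{y,w,z\}$. Restrict to $|y-z|\sim s'$, where $s'\geq s$. By \eqref{geo}, $\mathsf m\lesssim1+m_{CL}(X_{\tau'},Y\setminus\tau')$. With the weights of the first case,
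\[
I_4^2\lesssim(ss')^{-8}\cdot L^{-2}(ss')^3\iint(1+m_{CL})^2|\gamma_3^\Phi|^2\cdot s^3\iint m_{2s'}|\gamma_3^\Psi|^2\lesssim(ss'L)^{-2}\Big(1+\frac{L^3}N\Big).
\]

The square roots are summable over the dyadic parameters, and the terms $L^3/N$ contribute $O(\delta^{1/2})$ in total. This proves the first claim. The terms in which $L$, $s$ or $s'$ is at least $R/2$ contribute $O(R^{-1}+\delta^{1/2})$.

Consider the remaining terms with $y$ exceptional. In the first two cases, Lemma \ref{lemcount}(d) gains a factor $R^{-2}+r^3/N^2$ in the part of $I^2$ which does not contain $L^3/N$. In the third case a point outside $\tau$ lies within $3r$ of $y$. In the fourth case a point of $Y\setminus\tau'$ does. So Lemma \ref{lemcount}(b), applied to $\gamma_3^\Psi$ and $\gamma_3^\Phi$ respectively, gains a factor $r^3/N^2$ there. This proves the second claim.

For the last claim repeat the four estimates per unit volume, with $\Phi=\eta$ on $q$ particles, $\Psi=\omega_{p+q}$, $N=1$, and no restriction on $L$. Lemma \ref{lemcount}(b) for $\Psi$ follows directly from \eqref{dyson}. The third case is absent. All multiplicities are bounded, so the terms $L^3/N$ are absent as well.
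\end{proof}

\subsection{The limiting fields and the reduced density matrix}

Fix a free ultrafilter on $\mathbb N$. Limits in $N$ are taken along it. The limits in Theorem \ref{main} will not depend on this choice, so they are ordinary limits.

Consider bounded sequences $\Psi=(\Psi_N)$ in $\F$ in which $\Psi_N$ has at most $N+O(1)$ particles, with scalar product $\lim\la\Phi_N,\Psi_N\ra$. Let $\K$ be their closure in the Hilbert space ultrapower of $\F$. By Lemma \ref{lemccr}, the $b_p^\delta(h)$ define bounded normal operators on $\K$ which commute with one another. The same lemma shows that
\[
b_3(h)=\lim_{\delta\to0}b_3^\delta(h)=\lim_{R\to\infty}b[\eta\one_{\rho\leq R}](h)
\]
exists in the operator norm of $\K$. By \eqref{comm} and Lemma \ref{lemtail},
\begin{equation}\label{formbd}
\big\|(1+NH)^{-1/2}\,N^2[b_p^\delta(h),H]\,(1+NH)^{-1/2}\big\|_{op}\leq C_\delta
\end{equation}
on states with at most $2N$ particles. Hence $[b_p^\delta(h),(1+NH)^{-1}]=O(1/N)$. So the fields commute with the operator $\mathsf R$ which $(1+NH)^{-1}$ defines on $\K$.

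Let $\K_E$ be the spectral subspace $\{\mathsf R\geq1/E\}$. It is invariant under the fields and their adjoints. We call its elements \emph{low energy vectors}, and write $\K_\infty$ for the closure of $\bigcup_E\K_E$. The operator $P_E=\theta((1+NH)/E)$ is the identity on $\K_E$. We therefore always represent a vector of $\K_E$ by states $\Psi_N$ with at most $2N$ particles and spectral support in $1+NH\leq2E$. Lemmas \ref{lemcount} and \ref{lemtail} apply to these, with constants depending on $E$. We usually drop the index $N$.

Write $\gamma_p(X)=\gamma_p^\Psi(X,\cdot)\in\F$. For a finite set $B$, define $\Psi_B(X)\in\F$ by
\[
\Psi_B(X)(Y)=\Theta(X,Y)\,\Psi\big((X+B)\cup Y\big),\qquad\Theta(X,Y)=1-\theta\big(d(X,Y)/r\big).
\]
This is the amplitude for finding the cluster $X+B$ with nothing else nearby. We also set
\[
\Gamma_p(h)\Psi=N^{-2}\int h(X/N)\,\gamma_p(X)\,dX .
\]
By Lemma \ref{lemcount}(a), $\|\Gamma_p(h)\|_{op}\leq C\|h\|_2$ on states with at most $2N$ particles.

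\begin{lemma}\label{lemone}
Let $\Psi$ be a low energy vector, and let $\Omega$ be a bounded set of configurations of $n$ points.
\begin{enumerate}
\item For $n\in\{1,3\}$, $\ \int_\Omega\int\|\Psi_B(X)-\eta(B)\gamma_n(X)\|^2dX\,dB=o(N)$.
\item For $n\in\{2,4,5,6\}$, $\ \int_\Omega\int\|\Psi_B(X)\|^2dX\,dB=O(1/N)$. This remains true with $\one_{d\geq r/2}$ in place of $\Theta$.
\item $b_p(h)\Psi=\Gamma_p(h)\Psi$ in $\K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{dec} at a point $x$ of $X+B$. On the set $d(X,Y)\geq r/2$, the point $x$ and the whole configuration determine the cluster, so no multiplicities occur. For $n\geq2$, the term $\gamma_1$ contributes $O(1/N)$ by Lemma \ref{lemcount}(b).

For $n\geq4$ the triple in the term $\sigma$ lies within the cluster and has a neighbour at bounded distance. So this term also contributes $O(1/N)$. For $n=2$ the triple consists of the cluster and a point at distance $\gtrsim r$, and it contributes $O(Nr^{-5})=o(1/N)$. This proves (b).

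For $n=3$ we have $\sigma=\eta(B)\gamma_3(X+X_B)$. For $n=1$ the term $\sigma$ contributes $O(Nr^{-2})$. Removing $\Theta$ from $\gamma_n$ costs $O(r^3/N)$, and removing the shift by $X_B$ costs $O(1/N)$. This proves (a).

For (c), insert $\Theta(X,Y)$ in the integrals defining $b_1(h)\Psi$ and $b[\eta\one_{\rho\leq R}](h)\Psi$. For each $Y$, the set $\{\Theta\neq1\}$ has volume $O(Nr^3)$. The expected number of triples with $\rho\leq R$ is $O(N)$ by Lemma \ref{lemcount}(c). By Cauchy-Schwarz the insertion changes the vector by $O(r^{3/2}/N)=o(1)$. Now use (a) and let $R\to\infty$.
\end{proof}

By Lemma \ref{lemcount}(a), the function $N\gamma_p(N\,\cdot)$ has squared norm at most $CE\|\Psi\|^2$ in $H^1(\R^3;\F)$. Choose test functions $h_i$ which are orthonormal in $H^{-1}$ and span a dense subspace of $H^1$. Lemma \ref{lemone}(c) gives
\[
\sum_{p,i}\|b_p(h_i)\Psi\|^2\leq CE\|\Psi\|^2\qquad(\Psi\in\K_E),
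\]
and $h\mapsto b_p(h)|_{\K_E}$ is continuous for the $H^{-1}$ norm. The joint spectrum of the fields on $\K_E$ can therefore be identified with a subset of
\[
\mathcal B_E=\{u=(u_1,u_3)\in H^1\times H^1:\ \|u\|_{H^1}^2\leq CE\},
\]
which is compact in the weak topology. We write $\widehat F$ or $[F]^\wedge$ for the operator associated with a bounded Borel function $F$ on $\mathcal B_E$. Thus $b_p(h)=[\int hu_p]^\wedge$. Every $\Psi\in\K_\infty$ has a spectral measure $\pi_\Psi$ on $H^1\times H^1$.

Let $(e_i)$ be an orthonormal basis of $L^2$ consisting of test functions. Multiplication by $h$ is compact from $H^1$ to $L^2$. So the expansion
\begin{equation}\label{expand}
h(X)\,N\gamma_p(NX)=\sum_ie_i(X)\,\Gamma_p(e_ih)\Psi
\end{equation}
converges in $L^2(dX;\F)$, uniformly in $N$.

The next lemma reduces Theorem \ref{main} to a statement about $\pi_\Psi$. The measures $\nu_{N,k}$ and the operator $\mu^{\Psi_N}$ are understood in macroscopic units.

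\begin{lemma}\label{lemdens}
Let $\Psi_N$ be normalized $N$ particle states with $\la\Psi_N,NH\Psi_N\ra\leq C$. Then $\Psi\in\K_\infty$, and for $p\in\{1,3\}$
\begin{equation}\label{dens}
\lim\int h^2\,d\nu_{N,p-1}=p\int\|hu_p\|_2^2\,d\pi_\Psi .
\end{equation}
Suppose that $\pi_\Psi$ is concentrated on $\{(z\phi,z^3\chi):|z|=1\}$, where $\|\phi\|_2^2+3\|\chi\|_2^2=1$. Then the conclusions (a) and (b) of Theorem \ref{main} hold for $\Psi_N$ and $(\phi,\chi)$.
\end{lemma}

\begin{proof}
We have $\|(1-P_E)\Psi_N\|^2\lesssim1/E$, so $\Psi\in\K_\infty$. Both sides of \eqref{dens} are bounded quadratic forms once they agree on low energy vectors. It suffices to treat those.

Let $s=N\ell_N$. In \eqref{dec}, the term $\gamma_1$ on $\{m_s\neq0\}$ and the term $\sigma$ on $\{m_s\neq2\}$ have squared norm $\lesssim s^3/N+N/s^2=o(N)$. The same bound holds for $\sigma-\eta\gamma_3$, since this difference vanishes unless $d\leq s$ or $\rho\geq s/20$. The left side of \eqref{dens} is thus $p\lim\int h^2\|N\gamma_p(NX)\|^2dX$. Now \eqref{expand} and Lemma \ref{lemone}(c) give \eqref{dens}.

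Under the additional hypothesis the two local limits have total mass one. Hence the particle distribution is tight, and (b) follows. For $f\in L^2$ we also have
\[
\la f,\mu^{\Psi_N}f\ra=\|b_1(\overline f)\Psi_N\|^2\to|\la f,\phi\ra|^2 .
\]
For convergence in operator norm it remains to show that $b_1(f_N)\Psi_N\to0$ if $\|f_N\|_2\leq1$ and $f_N\rightharpoonup0$. By tightness we may assume that the $f_N$ are supported in a fixed ball. Insert \eqref{dec}. The term $\gamma_1$ tends to zero because $\|f_N\|_{H^{-1}}\to0$. Triples with $\rho>R$ contribute $O(1/R)$.

For $\rho\leq R$, split $f_N$ at height $M$. In the bounded part, $x$ is confined for each $Y$ to a volume $O(NR^3)$, which gives $O(MR^{3/2}/N)$. The other part is supported on a set of measure at most $M^{-2}$. By Sobolev's inequality, $\|N\gamma_3(N\,\cdot)\|^2$ is bounded in $L^3$. So this part contributes $O(M^{-2/3})$. Let $N$ tend to infinity, and then $M$ and $R$.
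\end{proof}

\subsection{Identification of the collision terms}

The following lemma is the central step. It says that the amplitude of two nearby clusters is the product of their fields times the scattering state. No correlation structure has to be assumed, because on low energy vectors the local Schr\"odinger equation has energy zero in the limit.

\begin{lemma}\label{lemtwo}
Let $\Xi$ and $\Psi$ be low energy vectors, and let $n=p+q$ be as in Lemma \ref{lemscat}. Then the functions
\[
g_N(D)=N^{-1}\int h(X/N)\,\la\Xi,\Psi_D(X)\ra\,dX,\qquad|D|=n,
\]
converge weakly in $L^2_{\rm loc}$ to $\la\Xi,[\int hu_pu_q]^\wedge\Psi\ra\,\omega_n$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemone}(b), $g_N$ is bounded in $L^2_{\rm loc}$. Let $g$ be its weak limit. A fixed translation of $D$ can be moved to $h(X/N)\Theta(X,Y)$, which it changes by $O(1/r)$. So $g$ is translation invariant. By \eqref{liou} it suffices to show that $g\in\mathcal Z_n$ and to compute $c(g)$.

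\emph{Step 1: $\D'(g)<\infty$.} Let $n\geq4$. On a bounded set of configurations and for large $N$, the distant particles do not affect the cutoffs in Definition \ref{defamp}. Hence
\begin{equation}\label{ampg}
\gamma_l^{g_N}(x,B)=N^{-1}\iint h(X/N)\,\Theta(X,Y)\,\overline{\Xi(Y)}\,\gamma_l^\Psi\big(X+x,(X+B)\cup Y\big)\,dX\,dY .
\end{equation}
For $n=2$ and $l=1$ this holds up to an error tending to zero in $L^2_{\rm loc}$, by the bound $Nr^{-5}=o(1/N)$ in the proof of Lemma \ref{lemone}. Apply Cauchy-Schwarz to the right side of \eqref{ampg} and to its $x$-gradient. The cluster is determined by $X+x$ and the configuration. By weak lower semicontinuity, the part of $\D'(g)$ over any bounded set is therefore at most $\lim N\|h\|_2^2\|\Xi\|^2\D(\Psi)$. This is finite and independent of the set.

\emph{Step 2: $Hg=0$.} Let $w\in C_c^\infty(\R^{3n})$ be symmetric, and write $\int wg_N=\la\Xi,\mathsf b\Psi\ra$. By Lemma \ref{lemone}(b), the operator $\mathsf b$ so defined maps low energy vectors to bounded sequences. Both $NH\Psi$ and $NH\Xi$ are low energy vectors. Thus
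\[
\la\Xi,\mathsf bH\Psi\ra-\la H\Xi,\mathsf b\Psi\ra=O(1/N).
\]
On the support of $w\Theta$ the cluster does not interact with $Y$. Integration by parts shows that the left side equals
\[
\int(Hw)g_N+N^{-1}\iiint h(X/N)\,w(D)\sum_{y\in Y}\nabla_y\Theta\cdot\big(\overline\Xi\,\nabla_y\Psi-\Psi\,\nabla_y\overline\Xi\big)\,dX\,dD\,dY .
\]
Only the point $y$ nearest to $X$ contributes. It satisfies $r\leq|y-X|\leq2r$, and $|\nabla_y\Theta|\lesssim1/r$.

Use Cauchy-Schwarz. The squared factors containing $\Xi$ integrate to $O(r^3N)$, by Lemma \ref{lemcount}(a). In $(X+D)\cup Y$ the point $y$ is $(r/2,3r)$-exceptional. Given this configuration and $y$, there are only boundedly many possible clusters, because they are $r/2$ apart and within $3r$ of $y$. By Lemma \ref{lemcount}(d), the squared factors containing $\Psi$ integrate to $O(N/r^2+r^3/N)=O(r^3/N)$. The last term is therefore $O(r^2/N)=o(1)$, and $\int(Hw)g=0$.

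\emph{Step 3: the value of $c(g)$.} Define an operator $\mathsf c_X$ by $\mathsf c_X\Phi=\Phi(X\cup\cdot)$ if $q=1$ and $\mathsf c_X\Phi=\gamma_3^\Phi(X)$ if $q=3$. Put $\mathsf c(f)=\int f(X)\mathsf c_X\,dX$ and
\[
I_N(s)=N^{-1}\iint h(X/N)\,j_s(x-X)\,\la\Xi,\mathsf c_X\gamma_p^\Psi(x)\ra\,dX\,dx .
\]
We compare a microscopic and a macroscopic value of $s$.

Let $s=R$ be fixed. By Lemma \ref{lemcount}(b),
\[
\iint j_R(x-X)\,\|\mathsf c_X\gamma_p(x)\|^2dX\,dx\lesssim R^{-3}\iint m_{3R}|\gamma_p|^2\lesssim1/N .
\]
Inside the scalar product, replace $h(X/N)$ by $\int_{[0,1]^3}h((X-e)/N)\,\Theta(X-e,Y)\,de$. For every $Y$ the difference has squared $L^2(dX)$ norm $O(Nr^3)$. So $I_N(R)$ changes by $O(r^{3/2}/N)$. By \eqref{ampg} we obtain $\lim I_N(R)=c_R(g)$.

Next let $s=\eps N$. Expand the smooth kernel $h(X)j_\eps(x-X)$ as $\sum_if_i(X)f_i'(x)$, with test functions satisfying $\sum_i\|f_i\|_2\|f_i'\|_2<\infty$. Applying Lemma \ref{lemone}(c) twice gives
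\[
\lim I_N(\eps N)=\Big\la\Xi,\Op{\int h\,u_q\,(j_\eps*u_p)}\Psi\Big\ra .
\]

To compare the two, we use the bound
\begin{equation}\label{adj}
\|\mathsf c(f)^*\Xi\|^2\lesssim\|f\|_2^2+\Big(\int|f(X)|\,\big\|\mathsf c_X|\Xi|\big\|\,dX\Big)^2 .
\end{equation}
To prove it, write $(\mathsf c(f)^*\Xi)(Z)$ as a sum over points or isolated triples of $Z$, and square. The diagonal terms give $O(\|f\|_2^2)$. In the other terms the two clusters are disjoint. Deleting each from the distance cutoff of the other can only increase that cutoff, and what results is bounded by $\|\mathsf c(|f|)|\Xi|\|^2$.

Now $j_R-j_{\eps N}=\Div V$ for a radial field $V$ with $|V(x)|\lesssim|x|^{-2}\one_{R\leq|x|\leq2\eps N}$. Integrate by parts in $x$ and apply \eqref{adj} to $f=h(\cdot/N)V(x-\cdot)$. We have $\int\|\mathsf c_X|\Xi|\|^2dX\lesssim N$. So Young's inequality and Lemma \ref{lemcount}(a) give
\[
|I_N(R)-I_N(\eps N)|\lesssim N^{-1}\big(N^3\|V\|_2^2+N\|V\|_1^2\big)^{1/2}N^{-1/2}\lesssim R^{-1/2}+\eps .
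\]
Letting $R\to\infty$ and $\eps\to0$ yields $c(g)=\la\Xi,[\int hu_pu_q]^\wedge\Psi\ra$.
\end{proof}

Write \eqref{sys} as $i\partial_tu_p=\mathcal N_p(u)$, with $u=(\phi,\chi)$. By Rellich's theorem the functions $u\mapsto\int h\,\mathcal N_p(u)$ are continuous on $\mathcal B_E$.

\begin{proposition}\label{propcomm}
For $\Phi,\Psi\in\K_E$ and $p\in\{1,3\}$,
\[
\Big|\lim\la\Phi,N^2[b_p^\delta(h),H]\Psi\ra-\Big\la\Phi,\Op{\int h\,\mathcal N_p(u)}\Psi\Big\ra\Big|\leq o_\delta(1)\,\|\Phi\|\,\|\Psi\|,
\]
where $o_\delta(1)\to0$ as $\delta\to0$, for fixed $E$ and $h$.
\end{proposition}

\begin{proof}
Let $\Phi$ and $\Psi$ be unit vectors. The first term in \eqref{comm} gives the Laplacian.

By Lemma \ref{lemeta}, $N^6k_{\delta N}(N\,\cdot)$ converges in $L^2$ to a function $k^\delta$ supported in $\rho\leq2\delta$, with $\int k^\delta=\kappa$ and $\|k^\delta\|_1\lesssim1$. Approximate the kernel $h(X)k^\delta(\xi)$ in $L^2$ by sums of tensor products. This shows that on $\K_E$
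\[
S^\delta=\Op{\int h(X_\tau)\,k^\delta(\xi)\prod_{x\in\tau}u_1(x)\,d\tau}.
\]
As $\delta\to0$ the function in brackets tends to $\kappa\int hu_1^3$, uniformly on $\mathcal B_E$.

It remains to treat $T_p$. Let $\one_R$ restrict both $\diam A$ and $\diam B$ to be at most $R$. For $q=1,2,3$ put
\[
T_{pq}^R=\pint_{|B|=q}dB\int_{|A|=p}dA\ \one_R\,\eta(A)\,v(A,B)\int h(X)\,\big\la N\Phi_B(NX),N^2\Psi_{A\cup B}(NX)\big\ra\,dX .
\]
The sum $\sum_qT^R_{pq}$ arises from $\la\Phi,T_p\Psi\ra$ if, in the term of the pair $x\in A$, $y\in Y$, we replace $h(X_A/N)\theta_{\delta N}(A)$ by
\[
\sum_{y\in B\subset Y,\ |B|\leq3}\one_R\int_{[0,1]^3}h\big((X_B-e)/N\big)\,\Theta(X_B-e,Y\setminus B)^2\,de .
\]
For large $N$ at most one $B$ contributes, so this factor is bounded. It equals $h(X_A/N)+O(R/N)$ if $\diam A\leq R$ and $y$ is not $(R/2,3r)$-exceptional in $Y$. By Lemma \ref{lemtail},
\[
\lim\Big|\la\Phi,T_p\Psi\ra-\sum_qT_{pq}^R\Big|\lesssim R^{-1}+\delta^{1/2}.
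\]

Let $q\in\{1,3\}$. By Lemma \ref{lemone}(b), the right vector in $T^R_{pq}$ is bounded in $L^2$. By Lemma \ref{lemone}(a) we may replace the left one by $\eta(B)N\gamma_q^\Phi(NX)$. Expand this by \eqref{expand} and apply Lemma \ref{lemtwo} to each term, with test function $e_i$ and $\Xi=b_q(e_ih)\Phi$. Parseval's identity then gives
\[
\lim_{R\to\infty}\lim T_{pq}^R=\lambda_{pq}\Big\la\Phi,\Op{\int h\,|u_q|^2u_p}\Psi\Big\ra .
\]

For $(p,q)=(3,2)$, Lemma \ref{lemone}(b) applies to both vectors and gives $T^R_{32}=O(1/N)$.

For $(p,q)=(1,2)$, exchange the roles of $\Phi$ and $\Psi$ in the argument above. We obtain $\la\Phi,[\int h\,\overline{u_1}^{\,2}u_3]^\wedge\Psi\ra$ multiplied by
\[
3\int\eta\,\big(v(x_1-x_2)+v(x_1-x_3)\big)\,\omega_2(x_2-x_3)\,d\xi .
\]
The integrand is $\eta\,\h\,\omega_2(x_2-x_3)$. The constant therefore equals $3\lim_L\int k_L\,\omega_2(x_2-x_3)\,d\xi$, which is $3\kappa$ by Lemma \ref{lemeta}(b).
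\end{proof}

\subsection{Proof of Theorem \ref{main}}

We use the superposition principle of Ambrosio and Trevisan \cite[Theorem 7.1]{AT} in the following form. Let $\pi_t$, $0\leq t\leq T$, be a weakly continuous family of probability measures on $\R^{\mathbb N}$. Let $c=(c_i)$ be a Borel vector field with $\int_0^T\!\int|c_i|\,d\pi_t\,dt<\infty$ for each $i$. Suppose that
\[
\frac d{dt}\int F\,d\pi_t=\int\sum_ic_i\,\partial_iF\,d\pi_t
\]
for all $F\in C^1_b$ depending on finitely many coordinates. Then the $\pi_t$ are the time marginals of a probability measure on continuous paths which solve $\dot z=c(z)$ coordinatewise.

\emph{Uniqueness for \eqref{sys}.} This is Kato's argument \cite{K}. The difference $w$ of two solutions in $L^\infty_tH^1$ with equal initial values satisfies, by Strichartz' estimates,
\[
\|w\|_{L^{8/3}([0,T];L^4)}\leq CT^{1/4}\|w\|_{L^{8/3}([0,T];L^4)} .
\]
Here $C$ depends only on the $L^\infty_tL^4$ norms of the solutions. So $w=0$ for small $T$, and then for all times. The usual contraction argument gives local solutions in $C_tH^1$, so every solution in $L^\infty_tH^1$ is continuous in $H^1$. Solutions conserve $\|\phi\|_2^2+3\|\chi\|_2^2$. If $(\phi,\chi)$ is a solution and $|z|=1$, then so is $(z\phi,z^3\chi)$.

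\emph{The initial measure.} Since $\|b_1(h)\|_{op}\leq\|h\|_2$ on $\K$, we have $\|u_1\|_2\leq1$ almost everywhere. The assumption on $\mu^{\Psi_N^0}$ gives $\int|\la\phi^0,u_1\ra|^2d\pi_{\Psi^0}=1$. Hence $u_1=z\phi^0$ with $|z|=1$. By \eqref{dens}, $\int(\|u_1\|_2^2+3\|u_3\|_2^2)\,d\pi_{\Psi^0}\leq1$. Hence $u_3=0$.

\emph{The Liouville equation.} For large $E$ let $\Phi_N^t=P_{E/2}\Psi_N^t/\|P_{E/2}\Psi_N^0\|$. It solves $i\partial_t\Phi_N^t=N^2H\Phi_N^t$ and defines a unit vector of $\K_E$. Let $\pi_t$ be its spectral measure. Since $P_{E/2}$ commutes with the fields on $\K$, the measure $\pi_0$ is concentrated on $\{(z\phi^0,0):|z|=1\}$.

Let $F$ be a monomial in the variables $\int h_iu_p$ and their conjugates. Let $\mathcal LF$ be its derivative along \eqref{sys}, a continuous function on $\mathcal B_E$. Replace each variable in $F$ by $P_Eb_p^\delta(h_i)P_E$ or its adjoint, in any fixed order, and let $M_N(t)$ be the expectation of the product in $\Phi_N^t$. By \eqref{formbd}, $|M_N'|\leq C_\delta$. Also
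\[
\lim M_N(t)=\int F\,d\pi_t+o_\delta(1),
\]
uniformly in $t$. Hence $\pi_t$ is weakly continuous. For the same reason, if $t_N\to t$, the vector $(\Phi_N^{t_N})$ has spectral measure $\pi_t$.

Compute $M_N'$ by the Leibniz rule. The factors on either side of the differentiated one map $\K_E$ into itself. So Proposition \ref{propcomm} applies to every term and gives
\[
\lim M_N'(t_N)=\int\mathcal LF\,d\pi_t+o_\delta(1),
\]
uniformly over all such sequences $t_N$. Apply the mean value theorem to the real and imaginary parts of $M_N$ on an interval. Let $N\to\infty$, then $\delta\to0$, and then shrink the interval. Since $t\mapsto\int\mathcal LF\,d\pi_t$ is continuous, we obtain
\[
\frac d{dt}\int F\,d\pi_t=\int\mathcal LF\,d\pi_t .
\]
By polynomial approximation this extends to $C^1$ functions of finitely many variables.

\emph{Conclusion.} Use the real and imaginary parts of the $\int h_iu_p$ as coordinates. They embed $\mathcal B_E$ as a compact subset of $\R^{\mathbb N}$. The superposition principle represents $\pi_t$ on any interval $[0,T]$ by continuous paths. Almost every path stays in $\mathcal B_E$ and solves \eqref{sys}, with initial value $(z\phi^0,0)$ for some $z$. Negative times are treated in the same way.

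In particular $(\phi^t,\chi^t)$ exists globally. By uniqueness, $\pi_t$ is concentrated on $\{(z\phi^t,z^3\chi^t):|z|=1\}$. Since $\|\Phi_N^t-\Psi_N^t\|\lesssim E^{-1/2}$ uniformly in $N$ and $t$, so is $\pi_{\Psi^t}$. Lemma \ref{lemdens} gives (a) and (b). Duhamel's formula gives $\chi^t=-i\kappa t(\phi^0)^3+o(t)$ in $L^2$. With conservation of mass and Lemma \ref{lemeta}(b), this proves (c). \qed

\medskip

For small $t\neq0$, neither $\phi^t\chi^t$ nor $(\chi^t)^2$ vanishes identically. In Lemma \ref{lemtwo} take $\Psi=\Phi^t$ and $\Xi=[\int hu_pu_q]^\wedge\Phi^t$, with a suitable $h$. Its proof then produces $g\in\mathcal Z_{p+q}$ with $c(g)\neq0$. So $\omega_4$ and $\omega_6$ are nonzero, as announced.

\section{Construction of the interaction}\label{secex}

We now prove Theorem \ref{example}. The interaction consists of two spherical wells behind a high barrier:
\begin{equation}\label{defv}
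v(x)=\begin{cases}U(x)+\nu,&|x|<1,\\ M,&1\leq|x|\leq R_0,\\ 0,&|x|>R_0,\end{cases}
\qquad U(x)=\Lambda^2\dist\big(|x|,\{\tfrac13,\tfrac23\}\big)^2-\tfrac13E_3 .
\end{equation}
The number $E_3$ is defined below. We choose $\Lambda$, then $R_0\geq300$, and then $M$ large. Finally we tune $\nu\in[0,1]$. Three equally spaced particles on a line fit into the wells, and their three distances constrain only two degrees of freedom to first order. This lowers their zero point energy, so they bind before any other cluster does.

\subsection{The wells}

Let $\Omega_n$ be the convex set of configurations of $n$ labelled points with centre of mass $0$ and diameter less than $1$. Let $E_n$ be the lowest Dirichlet eigenvalue on $\Omega_n$ of
\[
-\Delta+\Lambda^2\sum_{i<k}\dist\big(|x_i-x_k|,\{\tfrac13,\tfrac23\}\big)^2 .
\]
Call a pair a \emph{bond} if its distance is less than $1$, and a \emph{barrier pair} if its distance lies in $[1,R_0]$. The bonds divide a configuration into connected components. A \emph{clique} is a component of diameter less than $1$.

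\begin{lemma}\label{lemwell}
For large $\Lambda$ the following hold.
\begin{enumerate}
\item The lowest Dirichlet eigenvalue of $-\Delta+\sum_{i<k}U(x_i-x_k)$ on $\Omega_n$ is zero for $n=3$ and positive for $n=2,4$.
\item There is an $M_0$ such that every component, other than a clique of at most four points, satisfies
\[
\sum_{\rm bonds}U+M_0\,\#\{\text{barrier pairs}\}\geq\#\{\text{bonds}\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first determine the configurations in which all distances are $\frac13$ or $\frac23$. For this purpose measure lengths in units of $\frac13$. A collinear triple cannot be extended. Indeed, the distances of a fourth point from it satisfy $d_1^2+d_3^2=2d_2^2+2$, which has no solution in $\{1,2\}$. So for $n\geq4$ all triangles are acute, and distance at most $1$ is an equivalence relation. If $\sum c_i=0$, then
\[
\Big|\sum_ic_ix_i\Big|^2=\frac12\sum_ic_i^2+\frac32\sum_{\text{classes }I}\Big(\sum_{i\in I}c_i\Big)^2 .
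\]
The points are therefore affinely independent, and $n\leq4$.

Let $G$ be the Gram matrix of the gradients of the $\binom n2$ distances. We claim that, as $\Lambda\to\infty$,
\begin{equation}\label{harm}
E_n/\Lambda\to\min\tr\sqrt G\qquad(n=2,3,4),
\end{equation}
where the minimum is over the configurations just described. This is the harmonic approximation, as in \cite{Si}. Localize to balls of radius $\Lambda^{-1/3}$, at a cost $O(\Lambda^{2/3})$. Away from its zeros the potential is of order $\Lambda^2$. On a ball near the zeros, replace the deviations of the distances by their linearization $\mathsf AZ+\mathsf b$ at the centre. The potential then lies between $(1\mp\eps)\Lambda^2|\mathsf AZ+\mathsf b|^2\mp C_\eps\Lambda^{2/3}$. The inequality $-\Delta+\Lambda^2|\mathsf AZ+\mathsf b|^2\geq\Lambda\tr\sqrt{\mathsf A\mathsf A^T}$ and continuity of $G$ give the lower bound. For the upper bound, take the oscillator ground state at a minimizing zero, constant along $\ker\mathsf A$, and cut it off at radius $\Lambda^{-1/3}$.

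The diagonal entries of $G$ are $2$. The entry of two adjacent edges is the cosine of their angle, and the other entries vanish. For $n=2$, $\tr\sqrt G=\sqrt2$. For the collinear triple the eigenvalues are $3,3,0$, so $\frac13\tr\sqrt G=2/\sqrt3$. In an acute triangle the squared cosines sum to less than $1$. For $n=4$ we thus have $\tr G=12$ and $\tr G^2\leq32$, and H\"older's inequality gives
\[
\tfrac16\tr\sqrt G\geq\tfrac16(\tr G)^{3/2}(\tr G^2)^{-1/2}\geq\sqrt{3/2}>2/\sqrt3 .
\]
By \eqref{harm}, $E_2$ and $E_4/6$ exceed $E_3/3$ for large $\Lambda$. This is (a). We also have $E_3/3\leq2\Lambda$.

For (b), choose $\varsigma<\frac16$ so small that any five points of diameter at most $1$ have a distance differing by more than $\varsigma$ from both $\frac13$ and $\frac23$. Call bonds with this property, and all barrier pairs, \emph{costly}. Pairs at distance at most $\frac16$ are costly. Let the component have $n$ points and $k$ costly pairs. Tiling by cubes of diameter $\frac16$ shows that it has at most $C(n+k)$ bonds.

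If every point belongs to a barrier pair in the component, then $n\leq2k$. Otherwise some point is bonded to all others, and the diameter is less than $2$. The tiling then gives $n\leq C(1+k)$, and $k\geq1$ by hypothesis. In both cases there are at most $Ck$ bonds, with $C$ independent of $\Lambda$. Every bond has $U\geq-2\Lambda$, and every costly bond has $U\geq\varsigma^2\Lambda^2-2\Lambda$. This gives (b).
\end{proof}

Fix such a $\Lambda$. In the rest of this section, constants are independent of large $M$ and of $\nu\in[0,1]$.

We add a divergence to the energy density to make it pointwise positive away from cliques of three. For $k=2,4$, let $f_k>0$ be the Dirichlet ground state of $-\Delta+\sum U$ on a slight dilation of $\Omega_k$, chosen so that the eigenvalue is still positive. Extend $\nabla\log f_k$ from $\overline\Omega_k$ to a $C^1$ vector field $J_k$ in the relative coordinates, equivariant under permutations and supported where the diameter is at most $2$. For some $\eps_0>0$,
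\begin{equation}\label{Jk}
\sum U-\Div J_k-(1+\eps_0)|J_k|^2\geq\eps_0\qquad\text{on }\overline\Omega_k .
\end{equation}
Define the Lipschitz field
\[
J(Z)=\sum_{B\subset Z,\ |B|\in\{2,4\}}\Big(1-\theta\big(\dist(B,Z\setminus B)/3\big)\Big)J_{|B|}(B),
\]
where each term has components only in the variables of $B$. The sets $B$ with nonzero terms are disjoint. We have
\begin{equation}\label{density}
\la\Psi,H\Psi\ra=\int\Big(|\nabla\Psi|^2+\sum v\,|\Psi|^2-\Div\big(J|\Psi|^2\big)\Big),
\end{equation}
and, in the variables of each particle,
\begin{equation}\label{square}
|\nabla\Psi|^2-\Div(J|\Psi|^2)\geq\frac{\eps_0}{1+\eps_0}|\nabla\Psi|^2-\big(\Div J+(1+\eps_0)|J|^2\big)|\Psi|^2 .
\end{equation}
For two particles and large $M$, these inequalities give $\int(2|\nabla f|^2+vf^2)\geq c\int(|\nabla f|^2+\one_{|x|<1}f^2)$, also for $f\in1+\dot H^1$. For the scattering solution the left side equals $8\pi a$. Hence $a>0$.

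\subsection{The trimer}

For three particles, $J$ is a field in $\xi$ which vanishes on $\Omega_3$. Put
\[
\e(\psi)=|\nabla_\xi\psi|^2+W|\psi|^2-\Div(J|\psi|^2).
\]
Let $P$ be the number of bonds, and let $B_L=\{\rho<L\}$. Note that $\Omega_3\subset B_1$. A configuration outside $\Omega_3$ either contains a barrier pair, or has at most one bond and all other distances above $R_0$. For large $M$, \eqref{Jk} and \eqref{square} therefore give
\begin{equation}\label{epos}
\e(\psi)\geq c\big(|\nabla\psi|^2+P|\psi|^2\big)+\tfrac M2\one_{B_{10}}|\psi|^2\qquad\text{outside }\Omega_3 .
\end{equation}
Let $\eta_D$ be the normalized positive Dirichlet ground state on $\Omega_3$. We use the following compactness statement several times.

\begin{quote}
$(*)$ Let $M\to\infty$ and $\nu\to\nu_\infty$. Let $\psi_M$ be bounded in $L^2(B_{10})$, with $\limsup\int_{B_{10}}\e(\psi_M)\leq0$. Then a subsequence converges in $H^1(B_{10})$ to a multiple of $\eta_D$. The limit is zero if $\nu_\infty>0$.
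\end{quote}

Indeed, by \eqref{epos} the sequence is bounded in $H^1$, and a weak limit $\psi$ lies in $H_0^1(\Omega_3)$. By Lemma \ref{lemwell}(a), its energy is at least $3\nu_\infty\|\psi\|^2$, with equality only for multiples of $\eta_D$. Lower semicontinuity then identifies $\psi$ and forces convergence of the gradient norms.

\begin{lemma}\label{lemtrimer}
Fix $R_0$ large. For every large $M$ there is a $\nu\in[0,1]$ for which Assumption \ref{Aeta} holds. As $M\to\infty$, we have $\nu\to0$ and $K_\eta\to0$, and $\eta\to\eta_D$ in $L^2$.
\end{lemma}

\begin{proof}
Let $L\geq10$. The lowest Dirichlet eigenvalue of $\h$ on $B_L$ is continuous in $\nu$. It is nonpositive at $\nu=0$, as the trial function $\eta_D$ shows. By \eqref{epos} and $(*)$, it is positive at $\nu=1$ once $M$ is large, independently of $L$. So it vanishes for some $\nu_{M,L}\in[0,1]$. Let $\eta_{M,L}$ be the positive eigenfunction, normalized in $L^2(B_{10})$. It is symmetric.

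By $(*)$, $\nu_{M,L}\to0$ and $\eta_{M,L}\to\eta_D$ in $H^1(B_{10})$ as $M\to\infty$, uniformly in $L$. On $1<\rho<10$ we have $W\geq0$, so $\eta_{M,L}$ is subharmonic there. Its supremum on $\rho=2$ is thus at most a number $\eps_M$ which tends to zero.

Extend $f_2$, as a function of the pair separation, from $|x|\leq1$ to a positive radial $C^2$ function equal to $1$ for $|x|\geq2$. Put
\[
S=\rho^{-4}\prod_{i<k}f_2(x_i-x_k).
\]
We claim that $\h S\geq0$ for $\rho\geq2$. If there is a barrier pair, then $\h S\geq(M-C)S$. If there is neither a barrier pair nor a bond, then $\h S=0$. In the remaining case there is one bond and $\rho\gtrsim R_0$, so $\h S\geq(c-C/R_0)S$. Here $c$ and $C$ do not depend on $R_0$, and we fix $R_0$ so that $c-C/R_0\geq0$.

By \eqref{epos}, the comparison principle holds on $2<\rho<L$. It gives $\eta_{M,L}\leq C\eps_M\rho^{-4}$ there. Let $L\to\infty$ along a subsequence and normalize. The limit is a bounded eigenfunction, and it is positive by Harnack's inequality.
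\end{proof}

\subsection{Verification of Assumption \ref{Acoer}}

Choose $\nu$ as in Lemma \ref{lemtrimer}. Call a particle \emph{single} if it belongs to no isolated triple. We split the integrand of \eqref{density} into a part for the single particles and a part for each isolated triple. An isolated triple has distance more than $90$ from all other particles. So its components of $J$ are those of the three particle field, and it interacts with the others only through barrier pairs. Each such pair gives $M/4$ to every isolated triple it meets. This leaves at least $M/2$ for the single particles.

\emph{The single particles.} They form a union of components. Use \eqref{square}, and treat the resulting potential terms as follows.
\begin{itemize}
\item A clique of two or four points which meets no barrier pair is covered by \eqref{Jk}.
\item A clique of three single particles has $d\leq100$, so it meets a barrier pair.
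\item Every remaining clique of two to four points, and every remaining set $B$ which contributes to $J$, meets a barrier pair and causes a bounded loss. Each barrier pair is charged boundedly often in this way.
\item All other bonds are covered by Lemma \ref{lemwell}(b).
\end{itemize}
For large $M$, this part of the integrand is therefore at least
\begin{equation}\label{singles}
c\sum_{x\text{ single}}\big(|\nabla_x\Psi|^2+m_1(x,Z\setminus x)|\Psi|^2\big).
\end{equation}

\emph{The isolated triples.} Fix the other particles $Y$, and put $\psi(X,\xi)=\Psi((X+\xi)\cup Y)$, $d=d(X,Y)$ and $L=d/20$. The triples contribute at least $\int\mathcal T\,dY$, where
\[
\mathcal T=\int_{d>100}dX\int_{B_{2L}}\Big(\tfrac13|\nabla_X\psi|^2+\e(\psi)+\tfrac M4\one_{d\leq200}|\psi|^2\Big)d\xi .
\]
Let $\gamma=\int\eta_0\psi\,d\xi$ and $\psi^\flat=\psi-\gamma\,\theta_L\eta$, so that $\int\eta_0\psi^\flat d\xi=0$. We shall show that $\mathcal T\geq c\,\mathcal G$, where
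\[
\mathcal G=\int_{d>100}\Big(|\nabla\gamma|^2+\one_{d\leq200}|\gamma|^2+\int_{B_{2L}}\big(|\nabla_X\psi^\flat|^2+|\nabla_\xi\psi^\flat|^2+P|\psi^\flat|^2\big)d\xi\Big)dX .
\]

The function $\theta_L\eta$ and its gradient vanish on $\partial B_{2L}$. Hence
\[
\int_{B_{2L}}\e(\psi)=\int_{B_{2L}}\e(\psi^\flat)+2\,\mathrm{Re}\,\overline\gamma\int k_L\psi^\flat+|\gamma|^2\int|\nabla\theta_L|^2\eta^2 .
\]
We have $\eta_0\to\eta_D$ in $L^2$ as $M\to\infty$. So $(*)$ and the orthogonality of $\psi^\flat$ to $\eta_0$ give $\int_{B_{10}}\e(\psi^\flat)\geq c\|\psi^\flat\|^2_{H^1(B_{10})}$ for large $M$. Outside $B_{10}$ we use \eqref{epos}.

The term $|\nabla_X\psi|^2$ controls $|\nabla\gamma|^2$. It also controls $\int|\nabla_X\psi^\flat|^2d\xi$, up to the error $Cd^{-4}|\gamma|^2$ caused by differentiating $\theta_L$. To bound this error, use polar coordinates $X=y+te$ in the Voronoi cell of each $y\in Y$. Along a ray $d=t$ runs through an interval $(100,T)$, and the measure is $t^2dt$. If $T>200$, then
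\begin{equation}\label{supg}
\sup_t|\gamma|^2\lesssim\int_{100}^T\big(|\partial_t\gamma|^2+\one_{t\leq200}|\gamma|^2\big)t^2dt .
\end{equation}
Thus $\int t^{-4}|\gamma|^2t^2dt$ is bounded by the right side of \eqref{supg}. For $T\leq200$ the same is trivially true. With Lemma \ref{lemeta}(a) we arrive at
\begin{equation}\label{almost}
\mathcal T\geq c\,\mathcal G-CK_\eta\int_{d>100}|\gamma|\,w\,dX,\qquad w=d^{-3}\|\psi^\flat(X,\cdot)\|_{L^2(B_{2L})} .
\end{equation}
If $Y$ is empty, then $L=\infty$ and the last term is absent.

The last term in \eqref{almost} is the conversion of a trimer into three atoms. A direct use of Cauchy-Schwarz would lose a logarithm here, so we estimate $w$ more carefully. Let $\mathcal G_e$ be the part of $\mathcal G$ on one ray. Apply \eqref{dyson} in the variable $x_1-x_2$ on a product of two balls inside $B_{2L}$, and then Poincar\'e's inequality on $B_{2L}$. This gives
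\[
\int_{B_{2L}}|\psi^\flat|^2\lesssim L^3\int_{B_{2L}}\big(|\nabla_\xi\psi^\flat|^2+P|\psi^\flat|^2\big).
\]
Also, $w(t)$ is the norm of $\psi^\flat(y+te,t\,\cdot)$ in $L^2(B_{1/10})$, and we may differentiate this in $t$. Together these facts give
\begin{equation}\label{wbounds}
\int_{100}^Tt^5w^2\,dt+\int_{100}^Tt^8|w'|^2\,dt\lesssim\mathcal G_e .
\end{equation}

For $T\leq200$, Cauchy-Schwarz now gives $\int|\gamma|\,w\,t^2dt\lesssim\mathcal G_e$. Let $200<T<\infty$. The first bound in \eqref{wbounds} yields $\int_{T/2}^Tw\,t^2dt\lesssim\mathcal G_e^{1/2}$. It also yields a point of $[T/2,T]$ at which $w\lesssim T^{-3}\mathcal G_e^{1/2}$. By the second bound,
\[
w(t)\lesssim\big(T^{-3}+t^{-7/2}\big)\mathcal G_e^{1/2}\qquad\text{for }100<t\leq T/2 .
\]
Hence $\int_{100}^Tw\,t^2dt\lesssim\mathcal G_e^{1/2}$, and this extends to $T=\infty$ by monotone convergence. With \eqref{supg} we get $\int|\gamma|\,w\,t^2dt\lesssim\mathcal G_e$ on every ray. The last term in \eqref{almost} is therefore at most $CK_\eta\mathcal G$. Since $K_\eta\to0$, we have $\mathcal T\geq c\,\mathcal G$ for all large $M$.

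\emph{Conclusion.} For a single particle, $\gamma_1=\Psi$. On an isolated triple,
\[
\gamma_3=\big(1-\theta(d/100)\big)\gamma,\qquad\gamma_1=\psi^\flat+\theta(d/100)\,\gamma\,\theta_L\eta .
\]
So $\D(\Psi)$ is bounded by a constant times the sum of $\int\mathcal G\,dY$ and the integral of \eqref{singles}. By \eqref{density} this is at most $C\la\Psi,H\Psi\ra$, with $C$ independent of the particle number. This proves Assumption \ref{Acoer} and completes the proof of Theorem \ref{example}. \qed

\end{document}
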